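\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathscr{D}}
\DeclareMathOperator{\sgn}{sgn}

\title[Self-Repelling Walks with Site Repulsion]{A Martingale Characterization of Polynomially Self-repelling Motion and Scaling Limits of Walks with Site Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the polynomially self-repelling motion $X$, with local time $L$, by a single martingale. Subject to a boundary condition, it is the only process for which $\frac12\int \sgn(X_t-y)L_t(y)^a\,dy$ is a local martingale with bracket $\int_0^tL_s(X_s)^{2a}ds$. We prove that this motion is the scaling limit of walks that are polynomially repelled by their site local times, their edge local times, or both. With site repulsion the local time profiles of the walk are not Markov chains. The same method constructs the self-repelling Brownian polymer with point interaction from zero initial local time, as the weak coupling limit of the Amit--Parisi--Peliti walk. The main tool is a comparison principle for anticipating solutions of a white noise equation.
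\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $(X_n)_{n\ge0}$ be a nearest neighbor walk on $\ZZ$ with $X_0=0$. Its site and edge local times are
\[
Z_n(x)=\#\{i\le n: X_i=x\},\qquad \ell_n(x)=\#\{i<n:\{X_i,X_{i+1}\}=\{x,x+1\}\}.
\]
Two non-increasing weight functions $w_e,w_s:\mathbb N_0\to(0,\infty)$ specify its law: on $\{X_n=x\}$,
\begin{equation}\label{eq:rule}
\frac{\PP(X_{n+1}=x+1\mid X_0,\dots,X_n)}{\PP(X_{n+1}=x-1\mid X_0,\dots,X_n)}
=\frac{w_e(\ell_n(x))\,w_s(Z_n(x+1))}{w_e(\ell_n(x-1))\,w_s(Z_n(x-1))}.
\end{equation}
We observe the walk on the space scale $N$ and the time scale $N^2$ in two regimes. Each regime comes with a function $r$.
\begin{itemize}
\item[(P)] \emph{Polynomial repulsion.} For $*\in\{e,s\}$ we have $w_*(k)/w_*(k+1)=1+(\alpha_*+o(1))/k$, and $a:=\alpha_e+2\alpha_s>0$. Here $r(u)=u^a$.
\item[(E)] \emph{Weak exponential repulsion.} We have $w_e\equiv1$ and $w_s(k)=e^{-bk/N}$ with $b>0$. Here $r(u)=e^{2bu}$.
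\end{itemize}

The walks with $w_s\equiv1$ are those of T\'oth \cite{T95,T96}. In his asymptotically free class, where $w_e$ tends to a positive constant, they converge to a Brownian motion perturbed at extrema (BMPE). This was proved by Kosygina, Mountford and Peterson \cite{KMP23} and by Liu and Wang \cite{LW24}. Both papers split the walk into a martingale and a drift, and show that every limit point satisfies
\begin{equation}\label{eq:bmpe}
X_t=B_t+\gamma\Big(\sup_{s\le t}X_s+\inf_{s\le t}X_s\Big).
\end{equation}
The uniqueness theorem for this equation \cite{PW97,CD99} then identifies the limit.

For polynomial edge repulsion the limit is not a BMPE \cite{KMP23}. Kosygina, Mar\^ech\'e, Mountford and Peterson \cite{KMMP26} recently proved convergence to a new process, the \emph{polynomially self-repelling motion} (PSRM), which was constructed independently by Yu \cite{Yu26}. It is defined through the joint law of its local time profiles. An equation of motion is discussed heuristically in \cite{KMMP26} and left for future study.

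The convergence proofs in all these works use a special feature of edge interaction. The steps from different sites come from independent urns, so the local time profiles are Markov chains in space. This fails under site repulsion, which is the interaction originally proposed by Amit, Parisi and Peliti \cite{APP83}. T\'oth and Vet\H o \cite{TV11} treated a continuous time variant in which the Markov property is restored. We know of no earlier scaling limit for the discrete time walk with site repulsion started from zero local times.

In this paper we find the counterpart of \eqref{eq:bmpe} for the PSRM and prove that it determines the process. The proof does not assume any spatial Markov property and is stable under small errors. It therefore also gives the scaling limit of \eqref{eq:rule}.

\subsection{Main Results}

\begin{definition}\label{def:motion}
Let $X$ be a continuous adapted process with $X_0=0$ and a jointly continuous occupation density $L_t(x)$. Put $H_t=L_t(X_t)$. We call $X$ an \emph{$r$-motion} if
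\begin{equation}\label{eq:mp}
M_t:=r(0)X_t+\frac12\int_\RR\sgn(X_t-y)\big(r(L_t(y))-r(0)\big)\,dy
\end{equation}
is a local martingale with $\langle M\rangle_t=\int_0^tr(H_s)^2ds$. If $r(0)=0$ we also impose the following boundary condition.
\begin{itemize}
\item[(B)] For each $x$, $L_t(x)\to\infty$ a.s. Moreover, a.s., $L_t(y)>0$ whenever $X_t\vee0<y<\sup_{s\le t}X_s$ or $\inf_{s\le t}X_s<y<X_t\wedge0$.
\end{itemize}
\end{definition}

The second part of (B) says that a point crossed in both directions carries positive local time. Formally, \eqref{eq:mp} is an integrated form of the singular equation
\[
dX_t=dB_t-\tfrac12\,\partial_x\big[\log r(L_t)\big](X_t)\,dt .
\]
For $r(u)=u^a$, letting $a\downarrow0$ in \eqref{eq:mp} gives \eqref{eq:bmpe} with $\gamma=1/2$.

\begin{theorem}\label{th:unique}
Let $r(u)=u^a$ with $a>0$, or $r(u)=e^{2bu}$ with $b>0$. Then an $r$-motion exists and is unique in law.
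\end{theorem}

Write $X^N_t=N^{-1}X_{\lfloor N^2t\rfloor}$ and $L^N_t(x)=N^{-1}Z_{\lfloor N^2t\rfloor}(\lfloor Nx\rfloor)$.

\begin{theorem}\label{th:main}
In both regimes (P) and (E),
\[
(X^N,L^N)\Longrightarrow(X,L)\qquad\text{as }N\to\infty
\]
in the topology of locally uniform convergence, where $X$ is the $r$-motion and $L$ is its local time.
\end{theorem}

For $w_s\equiv1$ the convergence is the result of \cite{KMMP26}. Hence the $u^a$-motion is the PSRM, normalized as the limit of T\'oth's walk with $w_e(k)=(k+1)^{-a}$, and Theorem~\ref{th:unique} characterizes that process. Theorem~\ref{th:main} shows that it is universal. For example, site repulsion with weight $(k+1)^{-\alpha}$ has the same limit as edge repulsion with weight $(k+1)^{-2\alpha}$, for every $\alpha>0$.

In regime (E) the formal equation is $dX_t=dB_t-b\,\partial_xL_t(X_t)dt$, the continuum model of \cite{APP83}. Giles and Gr\"afner \cite{GG25} constructed this polymer by the method of energy solutions, which is based on a stationary random initial profile. Here the initial profile is zero. We do not treat exponential site repulsion of fixed strength, for which the expected limit is the true self-repelling motion of \cite{TW98}.

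Several ingredients come from earlier work. The discrete martingale behind \eqref{eq:mp} is due to Davis \cite{Dav90}, and site versions of it appear in \cite{CK14,Sin14}. Reading a white noise off the path follows A\"id\'ekon, Hu and Shi \cite{AHS24}. In regime (P), the flow that describes the limiting profiles is due to Yu, see \cite{Yu26}. The local curves of Section~\ref{sec:flow} adapt the local sets of Schramm and Sheffield \cite{SS13}.

There are two new ingredients. The first is Proposition~\ref{prop:comp}. A profile satisfies a stochastic equation in the space variable, but we do not know that it is adapted in that variable. We show that it still lies below the adapted solution. The second is Lemma~\ref{lm:game}, a multiscale argument which shows that in regime (P) the walk cannot move quickly through regions of small local time.

\subsection{Organization of the Paper}
Section~\ref{sec:outline} derives both theorems from four lemmas. Section~\ref{sec:flow} studies the flow lines, proves the comparison principle and applies it to $r$-motions. Section~\ref{sec:walk} contains the estimates for the walk.

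\subsection{Notation}
\begin{enumerate}
\item $F(u)=\int_0^ur(v)\,dv$. The labels (P) and (E) also refer to the two choices of $r$.
\item $T_{x,h}=\inf\{t:L_t(x)\ge h\}$ for $h>0$, and $T^N_{x,h}$ is defined in the same way from $L^N$.
\item $\tau_K=\inf\{t:|X^N_t|\vee\sup_xL^N_t(x)\ge K\}$.
\item $W$ is a white noise on $\RR\times\RR_+$. Its coordinates $(z,u)$ are position and height.
\item Random terms $o(1)$ tend to zero in probability.
\end{enumerate}

\section{Uniqueness and Functional Limit Theorem: Proof of Theorems \ref{th:unique} and \ref{th:main}}\label{sec:outline}

We show that the local time profiles are fixed functions of a white noise, and recover the path from them.

\medskip
\textbf{Step 1: Flow lines.}
For $x\in\RR$ and $h>0$ consider the It\^o equation
\begin{equation}\label{eq:flow}
F(\Lambda(y))=F(h)+2\int_x^y\!\!\int_0^{\Lambda(z)}r(u)\,W(dz,du)+\int_x^y\big(r(\Lambda(z))-r(0)\sgn z\big)dz,\qquad y\ge x.
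\end{equation}
In Section~\ref{sub:lines} we construct a continuous solution $\Lambda^0_{x,h}\ge0$ that is a function of $W$. We extend it to $y\le x$ by the mirror construction, in which $z$ and $W$ both change sign. Let $\sigma^+=\sigma^+_{x,h}$ be its first zero in $[x\vee0,\infty)$, and let $\sigma^-=\sigma^-_{x,h}$ be its last zero in $(-\infty,x\wedge0]$. Put
\[
\Lambda_{x,h}=\Lambda^0_{x,h}\one_{[\sigma^-,\sigma^+]},\qquad t_{x,h}=\int_\RR\Lambda_{x,h}(y)\,dy.
\]

\begin{lemma}\label{lm:lines}
\begin{enumerate}[(a)]
\item Almost surely $x\vee0<\sigma^+<\infty$, and symmetrically for $\sigma^-$. In probability, $\sigma^+_{x,h}\to x$ as $h\to0$ for $x\ge0$, and $t_{0,h}\to\infty$ as $h\to\infty$.
\item In case (P), $\sqrt{(2a+1)\Lambda^0_{x,h}}$ is a reflected Brownian motion on each side of $x$. In case (E), $\Lambda^0_{x,h}=\Lambda_{x,h}$.
\item For $x\ne y$ and $h,k>0$, $\;\PP(\Lambda_{x,h}(y)<k)+\PP(\Lambda_{y,k}(x)<h)=1$.
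\end{enumerate}
\end{lemma}

\textbf{Step 2: Upper bounds on the profiles.}
Most of the paper is devoted to the next two lemmas.

\begin{lemma}\label{lm:cont}
Every $r$-motion can be coupled with a white noise so that, for each $(x,h)$, almost surely $T_{x,h}<\infty$ and $L_{T_{x,h}}\le\Lambda_{x,h}$.
\end{lemma}

\begin{lemma}\label{lm:disc}
The processes $X^N$ can be constructed from one white noise so that, for each $(x,h)$ and $\delta>0$, the following holds with probability tending to one. The time $T^N_{x,h}$ is finite, $X^N$ stays in $[\sigma^--\delta,\sigma^++\delta]$ until that time, and $L^N_{T^N_{x,h}}\le\Lambda_{x,h}+\delta$.
\end{lemma}

\textbf{Step 3: Identification of the profiles, and uniqueness.}
Fix $x\ne y$ and $h,k>0$. Let $A=\{\Lambda_{x,h}(y)<k\}$ and $A'=\{\Lambda_{y,k}(x)<h\}$. By Lemma~\ref{lm:disc}, outside events of vanishing probability, $A$ implies $T^N_{x,h}<T^N_{y,k}$ and $A'$ implies the reverse inequality. So $A\cap A'$ is null, and by Lemma~\ref{lm:lines}(c), $A'$ is a.s.\ the complement of $A$. Thus $\Lambda_{x,h}(y)\ge k$ implies $L^N_{T^N_{x,h}}(y)\ge k$, outside an event of vanishing probability. Together with Lemma~\ref{lm:disc} and an integration in $y$, this gives
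\begin{equation}\label{eq:RK}
L^N_{T^N_{x,h}}(y)\to\Lambda_{x,h}(y)\quad\text{and}\quad T^N_{x,h}\to t_{x,h}\qquad\text{in probability.}
\end{equation}

For an $r$-motion, the same argument with Lemma~\ref{lm:cont} gives $L_{T_{x,h}}=\Lambda_{x,h}$. Hence $T_{x,h}=t_{x,h}$ and $X_{t_{x,h}}=x$. The times $T_{x,h}$ with rational $x,h$ are dense, because during any time interval $L$ increases on a non-empty open set. So $X$ is a measurable function of $W$, and this function is the same for all $r$-motions. This proves uniqueness in law.

\medskip
\textbf{Step 4: Tightness.}

\begin{lemma}\label{lm:mart}
There are martingales $M^N$ such that for each $K$, uniformly in $t\le\tau_K$, the jumps of $M^N$ are $O(1/N)$, the value $M^N_t$ equals the right side of \eqref{eq:mp} for $(X^N,L^N)$ up to $o(1)$, and
\[
\langle M^N\rangle_t=\int_0^tr(L^N_s(X^N_s))^2ds+o(1).
\]
The pairs $(L^N,M^N)$ stopped at $\tau_K$ are tight, with continuous limit points.
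\end{lemma}

Fix a horizon $t$. By \eqref{eq:RK} and Lemmas~\ref{lm:lines}(a) and \ref{lm:disc}, the event $t<T^N_{0,h}<\tau_K$ has probability close to one if $h$, then $K$, then $N$ are large. So we may ignore the stopping.

Fix $\delta>0$ and cut $[-K,K]$ into cells with endpoints in $\delta\ZZ$. Apply Lemma~\ref{lm:disc} at the inner endpoint of each cell, with $h=\eps$ small. With probability close to one, $L^N\ge\eps$ at the inner endpoint of every cell by the time its outer endpoint is reached. By equicontinuity, from then on the integral of $r(L^N)$ over the cell is at least some $c>0$.

Suppose $s<s'\le t$ and $|X^N_{s'}-X^N_s|\ge2\delta$. Then a cell lies between the two positions, and Lemma~\ref{lm:mart} gives
\[
|M^N_{s'}-M^N_s|\ge c-\frac12\int\big(r(L^N_{s'})-r(L^N_s)\big)dy-o(1).
\]
By equicontinuity of $M^N$ and $L^N$, the difference $s'-s$ is then bounded below, with probability close to one. Hence $X^N$ is tight, with continuous limit points.

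\medskip
\textbf{Step 5: Convergence.}
Take a subsequential limit $(X,L,M)$, jointly with the curves $\Lambda_{x,h}$ for a countable set of $(x,h)$ that contains the rational points. Then $L$ is the occupation density of $X$. By Lemma~\ref{lm:mart} and the stability of local martingales with bounded jumps and of their brackets \cite[Chapters VI and IX]{JS03}, the process \eqref{eq:mp} is a local martingale with the required bracket.

By \eqref{eq:RK}, $L_{t_{x,h}}=\Lambda_{x,h}$. This gives $L_\infty(x)=\infty$, since any given $x$ can be included in the countable set. Next let $X_t\vee0<y<X_s$ with $s<t$. There are rationals $x\in(X_t\vee0,y)$ and $h$ with $L_s(x)<h<L_t(x)$, and then $s<t_{x,h}<t$. The profile $\Lambda_{x,h}\ge L_s$ does not vanish identically to the right of $y$. So $\sigma^+_{x,h}>y$ and $L_t(y)\ge\Lambda_{x,h}(y)>0$. With the mirror argument this proves (B).

Every limit point is therefore an $r$-motion. Together with Step 3, this proves both theorems. \qed

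\section{Flow Lines, Local Curves}\label{sec:flow}

\subsection{Flow Lines, Lemma \ref{lm:lines}}\label{sub:lines}
Let $\Lambda^\eps$ solve \eqref{eq:flow} with $r(\Lambda\vee\eps)$ in place of $r(\Lambda)$ in the drift. We take $0<\eps<h$ in case (P) and $\eps=0$ in case (E).

In the variable $F(\Lambda)$ the coefficients have at most linear growth. The drift is locally Lipschitz and is non-negative at zero. The noise coefficient satisfies $\int_v^{v'}r^2\le r(v')(F(v')-F(v))$ for $v<v'$. The Yamada--Watanabe argument for white noise equations \cite[Section 2]{DL12} therefore gives a pathwise unique non-negative strong solution, which is non-decreasing in $\eps$.

By It\^o's formula, above the level $\eps$ the solution is a diffusion with generator $\frac12s\,\partial_u^2+\mu_\pm\partial_u$, where
\begin{equation}\label{eq:gen}
s(u)=\frac4{r(u)^2}\int_0^ur^2,\qquad \mu_\pm(u)=\frac{s'(u)}4\pm\frac{r(0)}{r(u)}.
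\end{equation}
The drift is $\mu_+$ while $z$ moves toward the origin and $\mu_-$ while it moves away.

\begin{proof}[Proof of Lemma~\ref{lm:lines}]
In case (P), $s(u)=4u/(2a+1)$. So $\sqrt{(2a+1)\Lambda^\eps}$ is a Brownian motion plus an upward drift that acts only on $\{\Lambda^\eps<\eps\}$ and keeps it away from zero. It lies between the reflections of that Brownian motion at $0$ and at $\sqrt{(2a+1)\eps}$. Being monotone in $\eps$ and tight, $\Lambda^\eps$ converges locally uniformly as $\eps\downarrow0$. Its limit $\Lambda^0$ has the law stated in (b), and (a) follows.

In case (E), $s(u)=(1-e^{-4bu})/b$ and $\mu_\pm(u)=e^{-4bu}\pm e^{-2bu}$. These coefficients are bounded and $\mu_-\le0$. Zero is an entrance boundary for $\mu_+$. It is an exit boundary for $\mu_-$, and is reached in finite time. This gives (a) and (b).

For (c), let $U^+$ be the diffusion with drift $\mu_+$, reflected at zero in case (P). Let $U^-$ be the diffusion with drift $\mu_-$, absorbed at zero. Since $\mu_++\mu_-=s'/2$, the two have their scale and speed interchanged. With the boundary behavior just described they are Siegmund duals \cite{CR84,AOW19}, that is,
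\[
\PP_h(U^-_t\ge k)=\PP_k(U^+_t\le h),\qquad h,k,t>0.
\]
In case (P) this is the reflection principle. The law of $U_t^+$ has no atoms, so (c) follows when $xy\ge0$. If $x<0<y$, let $V$ and $V'$ be independent with the laws of $\Lambda_{x,h}(0)$ and $\Lambda_{y,k}(0)$. The two probabilities in (c) are then $\PP(V<V')$ and $\PP(V'<V)$.
\end{proof}

\subsection{Local Curves}
By a \emph{curve} we mean a bounded non-negative function on a compact interval $J$, with finitely many jumps and no other discontinuities. We restrict $W$ to $J\times\RR_+$.

\begin{definition}
A random curve $\Lambda$ is \emph{local} if there are a $\sigma$-field $\mathcal G$ and a decomposition $W=W_\Lambda+W^\Lambda$ into random linear functionals such that:
\begin{enumerate}[(i)]
\item $\Lambda$ and $W_\Lambda$ are $\mathcal G$-measurable, and $W_\Lambda(\varphi)=0$ on the event that $\varphi$ vanishes a.e.\ below $\Lambda$;
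\item given $\mathcal G$, the functional $W^\Lambda$ is a white noise on the region above $\Lambda$.
\end{enumerate}
For $\Lambda\le K$ we write $W_\Lambda[x,y]=W_\Lambda(r(u)\one_{[x,y]\times[0,K]})$.
\end{definition}

The process $y\mapsto W_\Lambda[x,y]$ is the difference of a Brownian motion and a conditionally Gaussian martingale, both with variance rate at most $Kr(K)^2$. It therefore has a continuous version, and these processes form a tight family for fixed $K$.

The flow line $\Lambda^\eps$ is local, with $W_{\Lambda^\eps}$ given by the It\^o integral. To see this, take an independent white noise and exchange it with $W$ above $\Lambda^\eps$. By L\'evy's theorem this produces two independent white noises. The curve is the strong solution driven by the one that agrees with $W$ below it, and we let that noise generate $\mathcal G$.

A \emph{staircase} of order $k$ is a curve with values in $2^{-k}\mathbb N$ that is constant on each of $2^k$ equal parts of $J$. Let $\hat\Lambda$ be the smallest such staircase above $\Lambda$.

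\begin{lemma}\label{lm:exp}
Let $\Lambda$ and $\Lambda'$ be local, and let $\Lambda'$ be a function of $W$. For each staircase $g$ let $\varphi_g\in L^2$ be deterministic and supported above $g$. Put $\psi=\varphi_{\hat\Lambda'}\one_{\{u\le\hat\Lambda(z)\}}$. Then $\EE\,\mathcal E(\psi)=1$, where $\mathcal E(\psi)=\exp(W(\psi)-\|\psi\|_2^2/2)$.
\end{lemma}

\begin{proof}
Let $f$ be a staircase. By locality, the noise above $f$ is independent of the pair formed by $\one_{\{\hat\Lambda=f\}}$ and the noise below $f$. The same holds for $\hat\Lambda'$ and $g$. As $\hat\Lambda'$ is a function of $W$, it follows that $\{\hat\Lambda'=g\}$ is measurable with respect to the noise below $g$.

Hence the noise above $f\vee g$ is independent of the pair formed by $\one_{\{\hat\Lambda=f,\hat\Lambda'=g\}}$ and the noise below $f\vee g$. This gives
\[
\EE\big[\mathcal E(\psi);\hat\Lambda=f,\hat\Lambda'=g\big]=\EE\big[\mathcal E(\varphi_g);\hat\Lambda=f,\hat\Lambda'=g\big].
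\]
The sum of the right side over $f$ is $\PP(\hat\Lambda'=g)$. Now sum over $g$.
\end{proof}

\subsection{The Comparison Principle}

\begin{proposition}\label{prop:comp}
Let $\Lambda_n\le K$ be local curves on $J=[x_0,x_1]$ with $\Lambda_n(x_0)\le h+o(1)$. Suppose that, uniformly in $x<y$ in $J$,
\begin{equation}\label{eq:sub}
F(\Lambda_n(y))-F(\Lambda_n(x))=2W_{\Lambda_n}[x,y]+\int_x^y\big(\theta_n(z)r(\Lambda_n(z))-r(0)\sgn z\big)dz+o(1),
\end{equation}
where the $\theta_n$ are arbitrary random functions with $|\theta_n|\le1$. Then $\sup_J(\Lambda_n-\Lambda^0_{x_0,h})^+\to0$ in probability.
\end{proposition}

\begin{proof}
It suffices to compare $\Lambda_n$ with $\Lambda'=\Lambda^\eps$ for fixed $\eps$. Constants may depend on $K$, $\eps$ and $J$. We will show that the positive part of the gap is a centered noise term plus a Lipschitz drift. The difficulty is to exclude a contribution from the zeros of the gap without using It\^o's formula.

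\emph{Reduction to staircases.} By \eqref{eq:sub} the jumps of $\Lambda_n$ are $o(1)$. Replace $\Lambda_n$ and $\Lambda'$ by $\hat\Lambda_n$ and $\hat\Lambda'$, of an order that grows sufficiently fast with $n$. By property (ii), the noise between a local curve and its staircase is conditionally Gaussian with vanishing variance. So both equations persist up to $o(1)$. Put $G=F(\hat\Lambda_n)-F(\hat\Lambda')$. For an interval $I$ and $m\in(0,\infty]$ let
\[
\Xi_m(I)=2W\big(r(u)\one\{z\in I,\ u\le\hat\Lambda_n(z),\ 0<F(u)-F(\hat\Lambda'(z))\le m\}\big).
\]
There are numbers $e_n\to0$ and events $E_n$ with $\PP(E_n)\to1$ on which the following holds. The jumps of $G$ and the value $G(x_0)$ are at most $e_n$ in absolute value and from above, respectively. Whenever $0\le G\le m$ on $I=[x,y]$,
\begin{equation}\label{eq:gap}
\Big|G(y)-G(x)-\Xi_m(I)-\int_Id(z)\,dz\Big|\le e_n,\qquad\text{where } -C\le d\le CG\le C'.
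\end{equation}
The upper bound on $d$ holds because $r(F^{-1}(\cdot)\vee\eps)$ is locally Lipschitz.

Apply Lemma~\ref{lm:exp} to real multiples of the integrand defining $\Xi_m(I)$. It shows that $\Xi_m(I)$ is centered and that
\[
\EE e^{\lambda\Xi_m(I)}\le e^{C\lambda^2(m\wedge1)|I|}\qquad\text{for all real }\lambda.
\]
Fix $y\in J$ and divide $[x_0,y]$ into blocks $I_j$ of length $\delta\le1$, the last one possibly shorter. By Kolmogorov's criterion, the variables
\[
\xi_j(m)=\sup_{I\subset I_j}\frac{|\Xi_m(I)|}{\sqrt{m\delta}\,(|I|/\delta)^{1/4}}
\]
have moments of all orders, bounded uniformly in $j,m,\delta,n$.

\emph{Blocks in which the gap is somewhere negative.} Work on $E_n$. Call $I_j$ \emph{mixed} if $\inf_{I_j}G<0$, and let $m_j=\sup_{I_j}G^+$. Let $P_j$ be the increment of $G^+$ over $I_j$ minus $\Xi_\infty(I_j)$. For every $m\ge m_j$ we have $\Xi_\infty(I_j)=\Xi_m(I_j)$, so
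\begin{equation}\label{eq:P}
|P_j|\le m+\xi_j(m)\sqrt{m\delta}.
\end{equation}
Suppose that $I_j$ is mixed and $m_j>\lambda\delta\ge12e_n$. Then $G$ crosses $[\lambda\delta/2,\lambda\delta]$ within the block. Let $\delta f_j(\lambda)$ be the measure of the part of $I_j$ where $G$ lies in this range. Applying \eqref{eq:gap} to the crossing gives
\begin{equation}\label{eq:cross}
\tfrac14\min(\lambda,\sqrt\lambda)\le\big(\xi_j(\lambda\delta)+C\big)f_j(\lambda)^{1/4}.
\end{equation}

First take $\lambda=2^i\ge1$. Since $f_j\le1$, the probability that $I_j$ is mixed and $m_j>2^i\delta$ decays faster than any power of $2^{-i}$. With \eqref{eq:P} this yields
\begin{equation}\label{eq:L2}
\EE[P_j^2;\ I_j\text{ mixed},\ E_n]\le C\delta^2.
\end{equation}

Next take $\lambda=\eta<1$ and an integer $q\ge1$. The ranges $[\eta\delta/2,\eta\delta]$ for $\delta=4^{-1},\dots,4^{-q}$ are disjoint. So for one of these values of $\delta$, which may depend on $n$, we have $\sum_j\delta\,\EE f_j(\eta)\le|J|/q$. Use this value. For large $n$, \eqref{eq:cross} and H\"older's inequality give
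\[
\sum_j\delta\,\PP(I_j\text{ mixed},\ m_j>\eta\delta,\ E_n)\le C\eta^{-1}q^{-1/4}.
\]
We bound the contribution of these blocks by \eqref{eq:L2} and the Cauchy--Schwarz inequality. For the blocks with $m_j\le\eta\delta$ we use \eqref{eq:P} with $m=\eta\delta$. The result is
\begin{equation}\label{eq:push}
\EE\Big[\sum_{j:\,I_j\text{ mixed}}|P_j|;\ E_n\Big]\le C\big(\eta^{1/2}+\eta^{-1/2}q^{-1/8}\big).
\end{equation}

\emph{Conclusion.} On a block that is not mixed, \eqref{eq:gap} gives $P_j\le C\int_{I_j}G^++e_n$. There are at most $C4^q$ blocks. The variable $\Xi_\infty([x_0,y])$ is centered and bounded in $L^2$, so its mean on $E_n$ tends to zero. Summing over the blocks, we find that $u_n(y)=\EE[G^+(y);E_n]$ satisfies
\[
u_n(y)\le C\int_{x_0}^yu_n(z)\,dz+C\big(\eta^{1/2}+\eta^{-1/2}q^{-1/8}\big)+o(1),
\]
uniformly in $y$. Apply Gronwall's lemma, and let $n\to\infty$, then $q\to\infty$, then $\eta\to0$. This gives $u_n\to0$. Finally, \eqref{eq:sub} and the tightness of $W_{\Lambda_n}[x_0,\cdot]$ make $F(\Lambda_n)$ asymptotically equicontinuous. So the convergence is uniform on $J$.
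\end{proof}

\subsection{Profiles of an $r$-motion, Lemma \ref{lm:cont}}

\begin{proof}[Proof of Lemma~\ref{lm:cont}]
The occupation formula gives
\begin{equation}\label{eq:occ}
\int_0^t\varphi(X_s,H_s)\,ds=\int_\RR\int_0^{L_t(z)}\varphi(z,u)\,du\,dz .
\end{equation}
In particular $H_s>0$ for a.e.\ $s$, and $B=\int dM/r(H)$ is a Brownian motion. With an independent white noise $\tilde W$, set
\[
W(\varphi)=\int_0^\infty\varphi(X_s,H_s)\,dB_s+\tilde W(\varphi\one_{\{u>L_\infty(z)\}}).
\]
Let $T$ be a bounded stopping time. By \eqref{eq:occ} and the exponential martingale, conditionally on the past at time $T$, the variable $W(\varphi)-\int_0^T\varphi(X_s,H_s)dB_s$ is centered Gaussian with variance $\|\varphi\one_{\{u>L_T(z)\}}\|_2^2$. Hence $W$ is a white noise and $L_T$ is local.

We now derive \eqref{eq:sub}. Fix $x\ne0$ and let $Y_t=\int_x^{X_t}r(L_t(y))dy$. By \eqref{eq:mp} and \eqref{eq:occ},
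\[
Y_t=-r(0)x+M_t+\frac12\int_0^t\sgn(X_s-x)\,r'(H_s)\,ds .
\]
For a.e.\ $s$ we have $Y_s\ne0$ and $\sgn Y_s=\sgn(X_s-x)$. So the right and left local times of $Y$ at zero coincide. Denote them by $\lambda_t$. We claim that $\lambda_t=F(L_t(x))$.

Suppose that $0<r_1<r(L_s(x))<r_2$ on a closed time interval. In the formula
\[
\lambda_t=\lim_{\eps\downarrow0}\eps^{-1}\int_0^t\one_{\{0<Y_s<\eps\}}r(H_s)^2ds,
\]
the indicator then lies between those of $\{0<X_s-x<\eps/r_2\}$ and $\{0<X_s-x<\eps/r_1\}$. So the increment of $\lambda$ lies between $r_1^2/r_2$ and $r_2^2/r_1$ times the increment of $L(x)$. Refining the interval gives $d\lambda=r(L(x))\,dL(x)$ as long as $r(L(x))>0$.

It remains to consider, in case (P), the initial period during which $L(x)=0$. By (B), during this period $X$ does not cross $x$ strictly in both directions. So the period splits into at most two intervals, on each of which $Y$ keeps one weak sign. On each of them one of the one-sided local times is constant, hence so is $\lambda$. The claim follows.

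Tanaka's formula now reads
\[
Y_t^+=r(0)x^-+\int_0^t\one_{\{X_s>x\}}dM_s+\frac12\int_x^\infty\big(r(L_t(z))-r(0)\big)dz+\frac12F(L_t(x)).
\]
Subtract the formulas for $x<y$ at a bounded stopping time $T$ with $L_T\le K$. We get
\[
F(L_T(y))-F(L_T(x))=2W_{L_T}[x,y]+\int_x^y\big(\sgn(z-X_T)\,r(L_T(z))-r(0)\sgn z\big)dz,
\]
and by continuity this holds for all $x<y$ at once.

Take for $T$ the minimum of $T_{x,h}$, a constant $t$, and the first time at which $\sup_yL(y)=K$. Proposition~\ref{prop:comp} and its mirror image give $L_T\le\Lambda^0_{x,h}$. Letting $K\to\infty$, we obtain $L_t\le\Lambda^0_{x,h}$ for all finite $t\le T_{x,h}$.

In case (E) this proves the lemma, since $\Lambda^0_{x,h}=\Lambda_{x,h}$ has finite area. In case (P), $T_{x,h}$ is finite by (B). At that time $X=x$ and $L(\sigma^\pm)=0$. By (B) again, $X$ has not left $[\sigma^-,\sigma^+]$.
\end{proof}

\section{Approximations for the Walk}\label{sec:walk}

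The multiscale argument needs estimates that tolerate an arbitrary behavior at some sites. We call a nearest neighbor process \emph{free} at $x$ if its steps from $x$ obey \eqref{eq:rule}.

\subsection{Regular Sites}
Let $k_n(x)$ be the number of steps taken from $x$ before time $n$. Let $\DD_n(x)$ be the number of right steps among them minus the number of left steps. Crossings of an edge alternate in direction, so
\begin{equation}\label{eq:count}
|k_n(x+1)-k_n(x)-\DD_n(x)-\DD_n(x+1)|\le2,\qquad|\ell_n(x)-k_n(x)-\DD_n(x)|\le1 .
\end{equation}
Given a \emph{tolerance} $A_x$, we call $x$ \emph{regular} at time $n$ if $|\DD_n(x)|\le A_x+k_n(x)^{2/3}$.

\begin{lemma}\label{lm:reg}
Suppose that $w_s(k)/w_s(k+1)\le1+C_0/(k+1)$ for all $k$, that $|A_{x\pm1}-A_x|\le1$, and that the process is free at $x$. Then the probability that $x$ becomes irregular before both of its neighbors do is at most $C\exp(-cA_x^{1/3})$. The constants depend only on $C_0$.
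\end{lemma}

\begin{proof}
We may assume that $A_x$ is large. By symmetry it suffices to bound positive deviations. Index the values of $\DD(x)$ by the number $k$ of steps from $x$. For a small $\theta>0$ put $\zeta_k=\DD_k-A_x-(1-\theta)k^{2/3}$.

Consider a step from $x$ made when $\zeta_k\ge0$, so that $k\ge A_x$, and when both neighbors are regular. Let $k_\pm$ be their local times. By \eqref{eq:count},
\[
k_+-k\ge(1-\theta)k^{2/3}-k_+^{2/3}-3,\qquad k_--k\le k_-^{2/3}-(1-\theta)k^{2/3}+3 .
\]
Hence $k_+\ge k-\theta k^{2/3}-3$ and $k_-\le k+3\theta k^{2/3}+9$. Since $\DD_k\ge A_x$, the edge weights favor the left. So the mean step is at most $C(\theta k^{2/3}+1)/k$. If $\theta$ is small, this is less than the increment of $(1-\theta)k^{2/3}$. Thus $\zeta$ has non-positive drift while it is non-negative.

Irregularity after $k$ steps means that $\zeta_k>\theta k^{2/3}$, and then $k>A_x$. In that case the martingale part of $\zeta$ has gained at least $\theta k^{2/3}-2$ since the last index $j$ with $\zeta_j<0$. By Azuma's inequality this has probability at most $Ce^{-ck^{1/3}}$ for each $j<k$. Sum over $j<k$ and $k>A_x$.
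\end{proof}

The hypothesis on $w_s$ holds in regime (P). In regime (E) it holds with $C_0=C_0(K)$ once $w_s$ is made constant above $KN$, and this has no effect before $\tau_K$. So for fixed $K,c>0$, with probability tending to one, all sites are regular with tolerance $c\sqrt N$ until $\tau_K$.

\subsection{The Martingale, Lemma \ref{lm:mart}}
Give the edge $\{x,x+1\}$ the resistance
\[
R_n(x)=\frac{c_N}{w_e(\ell_n(x))\,w_s(Z_n(x))\,w_s(Z_n(x+1))},
\]
where $c_N=w_e(N)w_s(N)^2$ in regime (P) and $c_N=1$ in regime (E). Let $E^+_n(x)$ and $E^-_n(x)$ be the sums of $R_i(x)$ over the times $i<n$ at which the edge is crossed to the right and to the left, respectively. If $x$ is free, then
\[
m_n(x)=E_n^+(x)-E_n^-(x-1)
\]
is a martingale. A step from $x$ adds $R_n(x)R_n(x-1)$ to its bracket.

\begin{lemma}\label{lm:edge}
Suppose that before time $n$ the sites $x$ and $x+1$ are regular with tolerance $O(\sqrt N)$ and have local times at most $KN$. Put $u=Z_n(x)/N$. Then, with deterministic and uniform errors,
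\begin{gather*}
R_n(x)=r(u)+o(1),\qquad N^{-1}E^+_n(x)=\tfrac12F(u)+o(1),\\
E^+_n(x)-E^-_n(x)=\tfrac12\sgn(X_n-x-\tfrac12)\,r(u)+\tfrac12\sgn(x+\tfrac12-X_0)\,r(0)+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:count}, the quantities $Z(x)$, $Z(x+1)$ and $\ell(x)$ differ by $O(N^{2/3})$ throughout. The first estimate follows, using monotonicity and regular variation of the weights in regime (P). Among the first $k$ steps from $x$, there are $k/2+O(N^{2/3})$ right steps. This gives the second estimate.

For the third, summation by parts gives
\[
E_n^+(x)-E_n^-(x)=R_n(x)\one_{\{X_n>x\}}-R_0(x)\one_{\{X_0>x\}}-\sum_{i<n}\big(R_{i+1}(x)-R_i(x)\big)\one_{\{X_{i+1}=x+1\}} .
\]
Since $R$ is non-decreasing, the first $\eps N$ arrivals at $x+1$ contribute at most $r(\eps)-r(0)+o(1)$ to the sum. For $k>\eps N$, the $k$-th arrival contributes
\[
\big(\alpha_s+\alpha_e\one_{\{X_i=x\}}+o(1)\big)\frac{r(k/N)}k\quad\text{in (P)},\qquad (b+o(1))\frac{r(k/N)}N\quad\text{in (E)}.
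\]
Among the first $k$ arrivals, $k/2+O(N^{2/3})$ come from $x$. So in both regimes the sum equals $\frac12(r(u)-r(0))+o(1)$.
\end{proof}

Let $M^N_t[x,y]=N^{-1}\sum_{\lfloor Nx\rfloor<z\le\lfloor Ny\rfloor}m_{\lfloor N^2t\rfloor}(z)$. Sum the identity
\[
E^+(z)-E^+(z-1)=m(z)-(E^+-E^-)(z-1)
\]
over $z$. Wherever Lemma~\ref{lm:edge} applies, we obtain uniformly in $x,y,t$
\begin{equation}\label{eq:dline}
F(L^N_t(y))-F(L^N_t(x))=2M^N_t[x,y]+\int_x^y\big(\sgn(z-X^N_t)\,r(L^N_t(z))-r(0)\sgn z\big)dz+o(1).
\end{equation}
In regime (P) the starting point plays no role here, because $r(0)=0$.

\begin{proof}[Proof of Lemma~\ref{lm:mart}]
Let $M^N_t=N^{-1}\sum_zm_{\lfloor N^2t\rfloor}(z)$. This is also $N^{-1}$ times the sum of $E^+-E^-$ over all edges. The statements about its jumps, value and bracket follow from Lemmas~\ref{lm:reg} and \ref{lm:edge}. They imply that the stopped $M^N$ is tight with continuous limit points.

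Before $\tau_K$ each site is visited $O(N)$ times and the resistances are bounded. Burkholder's inequality gives
\[
\EE\sup_{t\le\tau_K}|M^N_t[x,y]|^4\le C|y-x|^2,\qquad x,y\in N^{-1}\ZZ.
\]
By Kolmogorov's criterion and \eqref{eq:dline}, $L^N_t(\cdot)$ is asymptotically equicontinuous, uniformly in $t\le\tau_K$. For $s<t$, the function $L^N_t-L^N_s$ is non-negative with integral $t-s+o(1)$. So it is uniformly small when $t-s$ is small, which gives equicontinuity in time.
\end{proof}

\subsection{Embedding in White Noise}
Assign to the site $z$ the column $[z/N,(z+1)/N)\times\RR_+$. The noise of this column below height $u$, multiplied by $\sqrt N$, is a Brownian motion $\beta_z(u)$.

We generate a step from a free site $z$, with probability $p$ of going right, as follows. Run $\beta_z$ from the height used so far, until its increment reaches $2(1-p)/\sqrt N$ or $-2p/\sqrt N$. Step right in the first case and left in the second. Steps from other sites use independent randomness. This produces the correct law.

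\begin{lemma}\label{lm:embed}
Let $V_N$ be the set of sites whose columns meet $[x_0,x_1)\times\RR_+$, and suppose that they are free. Let $T$ be a finite stopping time of the process. Suppose that before $T$ these sites and their neighbors are regular with tolerance $O(\sqrt N)$ and have local times at most $KN$. Suppose also that $Z_T(\min V_N)\le hN+o(N)$. Then
\[
\max_{z\in V_N}\big(N^{-1}Z_T(z)-\Lambda^0_{x_0,h}(z/N)\big)^+\to0\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
A step uses a height with conditional mean $4p(1-p)/N$ and fourth moment $O(N^{-4})$. By regularity, $p=1/2+o(1)$ once $Z(z)\ge\eps N$. By Burkholder's inequality, the largest deviation of the used height in a column from its compensator has fourth moment $O(N^{-2})$. There are $O(N)$ columns. So for some $e_N\to0$, with probability tending to one, the used height stays within $e_N$ of $Z(z)/N$ in all columns until $T$.

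Stop the construction at $T$, or earlier if this bound fails. Let $\Lambda_N$ be the curve of used heights. By the strong Markov property, the unused noise is a white noise given the history. So $\Lambda_N$ is local.

During a step from $z$, the increment of $m(z)$ is $\bar R\sqrt N$ times the increment of $\beta_z$, where $\bar R=\frac12(R(z)+R(z-1))$. Hence $M^N[x,y]$ is the stochastic integral of $\bar R$ against $W$ over the used part of the corresponding columns. By Lemma~\ref{lm:edge}, $|\bar R-r(u)|\le e_N'$ there, for some deterministic $e_N'\to0$. So
\[
\EE\big|M^N[x,y]-W_{\Lambda_N}[x,y]\big|^4\le C(e_N')^4|y-x|^2
\]
for endpoints in $N^{-1}\ZZ$, up to a shift by one column. Kolmogorov's criterion makes the difference $o(1)$ uniformly. Thus \eqref{eq:dline} gives \eqref{eq:sub} for $\Lambda_N$, and Proposition~\ref{prop:comp} applies.
\end{proof}

\subsection{A Blocking Game}
This subsection concerns regime (P). There $\Lambda^0$ is reflected at zero, so Lemma~\ref{lm:embed} alone does not confine the walk. We need a lower bound, uniform in the scale, on the probability that fresh territory holds the walk back.

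For an integer $h\ge4$ define a game $\Gamma_h$. A token starts at $0$, with no previous local time. An opponent chooses each step from $0$, and from $-1$ the token returns to $0$. The sites $1,\dots,2h-1$ are free, and the tolerance is $\sqrt h$.
\begin{itemize}
\item The game is \emph{won} when the $h$-th step from $0$ is made, or when $0$ becomes irregular.
\item It is \emph{lost} when the token reaches $2h$, or when a free site becomes irregular.
\end{itemize}
Regularity bounds the number of steps from each site in turn, so the game has bounded length. The \emph{value} of a position is the least winning probability over the opponent's strategies. It is computed by backward induction, taking a minimum at $0$ and an average at the free sites. Let $v(h)$ be the initial value.

Consider any process that starts at or to the left of $z$ and is free at $z+1,\dots,z+2h-1$. It plays a copy of $\Gamma_h$ \emph{based at $z$}, in which its steps from $z$ are the opponent's moves. The value $V_n$ of the current position has martingale increments at the free sites of the copy and does not decrease otherwise. So the copy is lost with probability at most $1-v(h)$.

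\begin{lemma}\label{lm:game}
We have $v_*:=\inf_{h\ge4}v(h)>0$.
\end{lemma}

\begin{proof}
First, $v(h)>0$ for each $h$. Suppose that the steps from every free site follow the pattern left, left, right, left, right, and so on. Then these sites stay regular. Each of them makes either no right step or fewer right steps than its left neighbor. So the token does not reach $2h$, and the game is won. This pattern has probability bounded below, because the game has bounded length.

Now fix a large integer $\kappa$. Let $h'$ be large and $h=\lfloor h'/\kappa\rfloor$. Let $\PP$ be the law of $\Gamma_{h'}$ under an optimal opponent, and let $\mathcal W$ be the event that this game is won. Within it, consider the copies of $\Gamma_h$ based at $z_j=2hj$, for $1\le j<\kappa$.

Let $Y_j$ be $v(h)$ times the product of the ratios $V_{n+1}/V_n$ for copy $j$, taken over the steps from its free sites until it ends, with $0/0=1$. Then $Y_j$ is a martingale with $0\le Y_j\le V\le1$, and it vanishes if copy $j$ is lost. Different $Y_j$ never move at the same step, so their products are martingales. From now on $Y_j$ denotes the value at the end of $\Gamma_{h'}$.

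Define $\mathbb Q_j=(Y_j/v(h))\cdot\PP$. Under $\mathbb Q_j$, copy $j$ is never lost and the sites $1,\dots,z_j$ are still free. Give the sites $x\ge0$ the tolerance $A_x=\max(\sqrt h,\sqrt{h'}-x)$. Stop when $\Gamma_{h'}$ ends, when copy $j$ ends, or when one of the sites $1,\dots,z_j$ becomes irregular.

By Lemma~\ref{lm:reg}, the third cause of stopping has $\mathbb Q_j$-probability $o(1)$. Suppose it does not occur. Then $\Gamma_{h'}$ has not been lost, and $z_j$ is regular. So either $\mathcal W$ has occurred, or $h$ steps have been made from $z_j$.

At the stopping time $Z(1)\le\kappa h+o(h)$, by regularity. Apply Lemma~\ref{lm:embed} under $\mathbb Q_j$, with $N=h$, to the sites $1,\dots,z_j$ shifted by one. To do so, stop also when a local time on $[0,z_j+1]$ reaches $Kh$. By the same lemma this happens with a probability that is small for large $K$. We conclude that
\[
\liminf_{h'\to\infty}\mathbb Q_j(\mathcal W)\ge\PP\big(\Lambda^0_{0,\kappa}(2j)<1\big).
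\]
By Lemma~\ref{lm:lines}(b), the right side is at least $c\kappa^{-1/2}$ for $\kappa/2\le j<\kappa$. Choose $\kappa$ so that $\sum_j\mathbb Q_j(\mathcal W)\ge2$ for all large $h'$.

Let $u=\min(v(h),\kappa^{-2})$ and $U_j=uY_j/v(h)\in[0,1]$. We have $\sum_jU_j-\sum_{i<j}U_iU_j\le1$ and $\EE U_iU_j=u^2$ for $i\neq j$. Therefore
\[
v(h')=\PP(\mathcal W)\ge u\sum_j\mathbb Q_j(\mathcal W)-\kappa^2u^2\ge u .
\]
So $v(h')\ge\min(v(\lfloor h'/\kappa\rfloor),\kappa^{-2})$ for all large $h'$. The lemma follows by induction.
\end{proof}

\subsection{Control of the Range, Lemma \ref{lm:disc}}

\begin{proof}[Proof of Lemma~\ref{lm:disc}]
Generate every step of the walk from $W$ as above, and let $T=T^N_{x,h}\wedge\tau_K$. Lemmas~\ref{lm:reg} and \ref{lm:embed}, with their mirror images, give
\begin{equation}\label{eq:up}
L^N_T\le\Lambda^0_{x,h}+o(1)\qquad\text{uniformly on }[-K,K].
\end{equation}
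We claim that for every $\delta>0$,
\begin{equation}\label{eq:range}
\PP\Big(\sup_{t\le T}X^N_t>\sigma^++\delta\Big)\to0 .
\end{equation}
Assume this and its mirror image. When $K$ is large, \eqref{eq:up} and \eqref{eq:range} show that $T<\tau_K$ with probability close to one. Since $\Lambda^0_{x,h}$ is continuous and vanishes at $\sigma^\pm$, the lemma follows.

In regime (E) it suffices to fix $0<y<y'$ and to exclude that $\sigma^+<y$ while $X^N$ reaches $y'$ by time $T$. On this event, \eqref{eq:up} and Lemma~\ref{lm:lines}(b) give $L^N=o(1)$ on $[y,y']$ at the hitting time of $y'$. So the bracket of $M^N[y,y']$ is $o(1)$ at that time, and hence so is $M^N[y,y']$. Then \eqref{eq:dline} reads $0=-2r(0)(y'-y)+o(1)$. The event therefore has vanishing probability.

In regime (P), fix a small $\eps>0$ and let $h_N=\lfloor\eps N\rfloor$. Consider the copies of $\Gamma_{h_N}$ based at the points $z_j=2h_Nj>N(x\vee0)$. Call $j$ \emph{marked} if $\Lambda^0_{x,h}(z_j/N)<\eps/2$.

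Let $\mathcal H_j$ be generated by the columns of the sites up to $z_j$. This $\sigma$-field determines the marks up to $j$. It also determines the walk until it first reaches $z_j$, and hence which of the earlier copies are lost. Given $\mathcal H_j$, the sites beyond $z_j$ are still free. So copy $j$ is lost with conditional probability at most $1-v_*$. For any integer $q$, the first $q$ marked copies are thus all lost with probability at most $(1-v_*)^q$.

With probability tending to one, \eqref{eq:up} holds with error less than $\eps/4$, and all sites are regular with tolerance $\sqrt{h_N}$ until $T$. On this event no marked copy is won by time $T$. So every marked copy that the walk has crossed by time $T$ is lost.

Finally, after $\sigma^+$ the process $\sqrt{(2a+1)\Lambda^0_{x,h}}$ is a reflected Brownian motion started at zero. By scaling and recurrence, the number of marked points $z_j/N$ in $[\sigma^+,\sigma^++\delta/2]$ is at least $q$ with probability tending to one as $\eps\to0$, uniformly in large $N$. Hence the upper limit of the probability in \eqref{eq:range} is at most $(1-v_*)^q$. By Lemma~\ref{lm:game}, this tends to zero as $q\to\infty$.
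\end{proof}

\end{document}
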